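# The van der Waerden conjecture for integer matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge3$, we prove that the number of $n\times n$ integer matrices of norm at most $T$ whose characteristic polynomial does not have Galois group $S_n$ is $c\,T^{n^2-n+1}\log T+O(T^{n^2-n+1})$, with an explicit constant $c>0$. This proves conjectures of Rivin and of Anderson and O'Dorney. The proof applies the resolvent and determinant method of Chow and Dietmann inside arithmetic progressions of large modulus. It also uses an essentially optimal uniform bound for the number of integer matrices with a given squarefree characteristic polynomial, which we prove.

## 1. Introduction

Fix a norm $\|\cdot\|$ on the real $n\times n$ matrices, for example the largest absolute value of an entry. Write $\chi_A(x)=\det(xI-A)$. Let $M_n(T)$ be the number of integer matrices with $\|A\|\le T$ for which $\chi_A$ does not have Galois group $S_n$. Let $R_n(T)\le M_n(T)$ be the number for which $\chi_A$ is reducible.

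Rivin conjectured that $R_n(T)\asymp T^{n^2-n+1}\log T$ (see [AO, §1]). Anderson and O'Dorney [AO, Conjecture 1.2] strengthened this to
$$M_n(T)\asymp T^{n^2-n+1}\log T .$$
This is the matrix analogue of van der Waerden's conjecture on polynomials, which was studied in [CD] and proved in [Bh].

### Previous results

The lower bound comes from matrices with an integer eigenvalue and follows from work of Katznelson [Ka]. For $n=2$, Martin and Wong [MW] found an asymptotic formula.

For general $n$, Anderson and O'Dorney proved $M_n(T)\ll T^{n^2-1/2}\log T$. They also bounded by $T^{n^2-1+\varepsilon}$ the contribution of primitive fields of discriminant at least $T^2$. Browning, Gundlach and Sawin [BGS, Theorem 1.4] made further progress on $M_n(T)$, and for primitive Galois groups their argument passes through this same estimate $T^{n^2-1+\varepsilon}$. (I have seen only part of [BGS], and nothing below depends on it.) To my knowledge, no exponent below $n^2-1$ was known for general $n$.

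A related conjecture of Habegger, Ostafe and Shparlinski [HOS, Conjecture 1.1] predicts that, uniformly in $f$, at most $T^{n(n-1)/2+o(1)}$ of our matrices have characteristic polynomial $f$. Uniform bounds for general $n$ appear in [HOS] and [BGS]. Habegger [Ha] proved the bound $O(T^3(\log T)^6)$ for $n=3$. Asymptotic formulas for fixed $f$ are known [EMS, LSZ], but they are not uniform in $f$.

### New results

Throughout, $m=n(n-1)/2$. For a unit vector $\omega\in\mathbb R^n$, let $W(\omega)$ be the $(2m+1)$-dimensional Euclidean volume of
$$\{A:\ \|A\|\le1,\ A\omega\in\mathbb R\omega\}.$$

**Theorem 1.** *Let $n\ge3$. Then*
$$M_n(T)=c\,T^{n^2-n+1}\log T+O(T^{n^2-n+1}),\qquad c=\frac{n-1}{2\zeta(n)}\int_{S^{n-1}}W(\omega)\,d\omega ,$$
*where $d\omega$ is surface measure. The same formula holds for $R_n(T)$. If $n\neq4$, only $O(T^{n^2-n+1/2+\varepsilon})$ of the matrices counted by $M_n(T)$ have no integer eigenvalue.*

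There are two main ingredients. A matrix is *cyclic* if its minimal and characteristic polynomials agree.

**Theorem 2.** *Let $n\ge2$. Uniformly in monic $f\in\mathbb Z[x]$ of degree $n$, there are $O(T^{m+\varepsilon})$ cyclic integer matrices with $\|A\|\le T$ and $\chi_A=f$. In particular, the conjecture of [HOS] holds uniformly over squarefree $f$.*

Write $f=x^n+a_1x^{n-1}+\dots+a_n$. Call $f$ *symmetric* if $n=4$ and $f(x-a_1/4)$ is even. Call $f$ *exceptional* if it is irreducible, is not symmetric, and has Galois group other than $S_n$.

**Theorem 3.** *Let $n\ge3$. There are $O(T^{m+1/2+\varepsilon})$ exceptional monic $f\in\mathbb Z[x]$ of degree $n$ whose roots all have modulus at most $T$.*

### The method

Chow and Dietmann [CD], building on [Di], fix most coefficients of a polynomial and show that the remaining family has Galois group $S_n$ over its function field. A resolvent is then irreducible, and the determinant method bounds its integer zeros *uniformly in its coefficients*.

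We use this uniformity to apply their idea inside an arithmetic progression of arbitrary modulus. The progressions come from Bhargava's congruences at ramified primes and his double discriminant [Bh]. In the critical range, those congruences alone give the exponent $m+1+\varepsilon$ in Theorem 3, which is just too weak for the conjecture. The resolvent saves a further $T^{1/2}$.

Theorem 2 is a quantitative form of the Latimer–MacDuffee correspondence between matrices and ideals. The main term is computed by a lattice argument in the spirit of [Ka].

### Conventions and quoted results

We assume $T\ge2$. Implied constants depend only on $n$, $\varepsilon$ and the norm. The value of $\varepsilon>0$ may change from line to line, and $|v|$ denotes Euclidean length. Besides textbook results, we use the following.

**(A) Lopsided Bombieri–Pila** ([BHB], in the form of [CD, Theorem 2.2]). Let $F\in\mathbb Z[s,y]$ be irreducible over $\mathbb Q$, and let $B_1,B_2\ge2$. Let $B$ be the maximum of $B_1^iB_2^j$ over the monomials $s^iy^j$ of $F$. The number of integer zeros with $|s|\le B_1$ and $|y|\le B_2$ is
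$$O_{\deg F,\varepsilon}\Big(B^\varepsilon\exp\frac{\log B_1\log B_2}{\log B}\Big).$$

**(B) Schmidt** [Sc]. For $n\ge3$, there are $O(X^n)$ primitive rank two sublattices of $\mathbb Z^n$ of covolume at most $X$.

**(C) Jordan.** A primitive subgroup of $S_n$ containing a transposition is $S_n$.

**(D) Lattice points.** Let $\Lambda$ be a lattice of rank $r\le n^2$ and covolume $\Delta$, with largest successive minimum $\mu\ll T$. Let $\mathcal B\subset\Lambda\otimes\mathbb R$ be a convex body inside a ball of radius $O(1)$ about $0$. Then
$$\#(\Lambda\cap T\mathcal B)=\frac{T^r}{\Delta}\big(\operatorname{vol}\mathcal B+O(\mu/T)\big).$$
This remains true after removing the zeros of a nonzero polynomial of bounded degree on $\Lambda\otimes\mathbb R$.

To see (D), take a reduced basis. Its fundamental cell has diameter $O(\mu)$, which gives the formula. In this basis the points lie in a box of volume $O(T^r/\Delta)$ whose sides are all $\gg T/\mu$. The polynomial vanishes on a proportion $O(\mu/T)$ of that box.

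## 2. Proof of Theorem 2

Write $N(J)$ for the index of an ideal $J$. The next lemma also follows from formulas of Lustig and Segal for ideal zeta functions [Lu, Se]. We give a direct proof.

**Lemma 4.** *Uniformly in monic $f$ of degree $n$, we have $\sum_J N(J)^{-1-\varepsilon}\ll1$, where $J$ runs over the ideals of finite index in $\mathbb Z[x]/(f)$.*

*Proof.* Let $S$ be the localisation of $\mathbb Z[x]$ at a maximal ideal $(p,\phi)$, with residue field of size $q$. Then $S/pS$ is a discrete valuation ring with uniformiser $\phi$. For an ideal $J\subset S$ of finite index, define $j(J)\ge0$ and $J'\supset J$ by
$$J+pS=(p,\phi^{j(J)}),\qquad J'=\{s\in S:ps\in J\}.$$
Then $N(J)=q^{j(J)}N(J')$ and $j(J')\le j(J)$.

Since $J\cap pS=pJ'$, we have $J=pJ'+S(\phi^{j(J)}+ph)$ for some $h\in S$. Given $J'$ and $j(J)$, the ideal $J$ depends only on $h$ modulo $J'$. Moreover $ph\equiv-\phi^{j(J)}\pmod{J'}$. The kernel of multiplication by $p$ on $S/J'$ has the same size as its cokernel, namely $q^{j(J')}$. So there are at most $q^{j(J')}$ choices for $J$.

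The numbers $j(J)\ge j(J')\ge j(J'')\ge\cdots$ form a partition $\lambda$. By iteration, at most $q^{|\lambda|-\lambda_1}$ ideals give $\lambda$, and each has index $q^{|\lambda|}$. Passing to conjugate partitions,
$$\sum_{J\subset S}N(J)^{-1-\varepsilon}\le\sum_\lambda q^{-\lambda_1-\varepsilon|\lambda|}=\prod_{k\ge1}(1-q^{-1-k\varepsilon})^{-1}.$$
For each $p$, at most $n$ maximal ideals contain both $p$ and $f$, and each has $q\ge p$. By the Chinese remainder theorem, the sum in the lemma is at most $\prod_{k\ge1}\zeta(1+k\varepsilon)^n<\infty$. ∎

Identify polynomials of degree less than $n$ with row vectors, using the basis $x^{n-1},\dots,x,1$. Let $C$ be the matrix of multiplication by $x$ modulo $f$, acting on the right. Fix a Haar measure on $\mathrm{GL}_n(\mathbb R)$, which is both left and right invariant.

**Lemma 5.** *Fix $\kappa\ge1$, and let $N\ge1$. Uniformly in $f$, the set*
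$$\Omega_N=\{X\in\mathrm{GL}_n(\mathbb R):\ \|XCX^{-1}\|\le\kappa T,\ \ |Xe_1|\le\kappa,\ \ |\det X|\ge N/\kappa\}$$
*has measure $O_\kappa(T^m(\log T)^n/N)$.*

*Proof.* Write $X=kbu$, with $k$ orthogonal, $b=\operatorname{diag}(b_1,\dots,b_n)$ positive, and $u$ upper unitriangular. Up to a constant, Haar measure is
$$\prod_{i<j}\frac{b_i}{b_j}\ dk\ \prod_i\frac{db_i}{b_i}\ du .$$
Row $i$ of $u$ is a monic polynomial $u_i$ of degree $n-i$.

For $X\in\Omega_N$, the matrix $H=buCu^{-1}b^{-1}$ has entries $O(T)$. For $i\ge2$, row $i$ of the identity $uC=b^{-1}Hbu$ reads
$$xu_i=\sum_j (b_j/b_i)H_{ij}u_j .$$
No reduction modulo $f$ occurs here, since $\deg(xu_i)<n$. Comparing degrees and leading coefficients gives $H_{i,i-1}=b_i/b_{i-1}$ and
$$u_{i-1}=xu_i-\sum_{j\ge i}(b_j/b_i)H_{ij}u_j .$$

Given $b$ and $u_i,\dots,u_n$, the polynomial $u_{i-1}$ therefore lies in a parallelepiped of volume $\ll\prod_{j\ge i}(Tb_j/b_i)$. So for fixed $b$, the admissible $u$ have measure $\ll T^m\prod_{2\le i<j}b_j/b_i$. Multiplying by the Haar density gives
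$$T^m\prod_{j\ge2}\frac{b_1}{b_j}=\frac{T^m\,b_1^n}{|\det X|}\ll\frac{T^m}{N},$$
because $b_1=|Xe_1|\le\kappa$.

Finally, $b_i/b_{i-1}\ll T$ gives $b_i\ll T^{i-1}$. Since $\prod b_i\gg1$, also $b_i\gg T^{-m}$. Integration over $b$ thus contributes $O((\log T)^n)$. ∎

*Proof of Theorem 2.* Let $A$ be one of the matrices to be counted. As $A$ is cyclic, $\det(v,Av,\dots,A^{n-1}v)$ is a nonzero polynomial of degree $n$ in the column vector $v$. Choose $v\in\{0,\dots,n\}^n$ at which it does not vanish.

Let $P_A$ be the integer matrix whose rows are the $n$ entries of the polynomial vector
$$\operatorname{adj}(xI-A)\,v=\sum_{j=0}^{n-1}x^{n-1-j}(A^j+a_1A^{j-1}+\dots+a_jI)v .$$
The first column of $P_A$ is $v$, and
$$0<|\det P_A|=|\det(v,Av,\dots,A^{n-1}v)|\ll T^m.$$
The identity $(xI-A)\operatorname{adj}(xI-A)v=f(x)v$ gives $P_AC=AP_A$. Hence $P_A$ determines $A$. It also follows that the row lattice of $P_A$ is an ideal $J_A$ of $\mathbb Z[x]/(f)$, of index $|\det P_A|$.

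Fix a compact neighbourhood $U$ of $I$ in $\mathrm{GL}_n(\mathbb R)$ with $U^{-1}U\cap\mathrm{GL}_n(\mathbb Z)=\{I\}$, and fix an ideal $J$. The matrices $P_A$ with $J_A=J$ differ by left multiplication by $\mathrm{GL}_n(\mathbb Z)$. So the sets $UP_A$ are disjoint, and each has the same measure as $U$.

For $Y\in U$ we have $(YP_A)C(YP_A)^{-1}=YAY^{-1}$ and $YP_Ae_1=Yv$. Thus all these sets lie in $\Omega_{N(J)}$ for some $\kappa\ll1$. By Lemma 5, there are $O(T^m(\log T)^n/N(J))$ matrices with $J_A=J$. Summing over $N(J)\ll T^m$ by Lemma 4 proves the theorem. ∎

## 3. Proof of Theorem 3

Let $\mathcal P(T)$ be the set of monic integer polynomials of degree $n$ with $a_1=0$ and all roots of modulus at most $T$. Their coefficients satisfy $a_i\ll T^i$.

Replacing each root $\alpha$ by $n\alpha+a_1$ sends the polynomials of Theorem 3 to exceptional members of $\mathcal P(2nT)$. This map has fibres of size $O(T)$. It therefore suffices to prove
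$$\#\{f\in\mathcal P(T):f\text{ exceptional}\}\ll T^{m-1/2+\varepsilon}.\tag{1}$$

For $f\in\mathcal P(T)$, write
$$f=g+a_n,\qquad g=x^n+a_2x^{n-2}+\dots+a_{n-1}x.$$
There are $O(T^{m-1})$ possible $g$. Call $g$ *good* if $g+t$ has Galois group $S_n$ over $\mathbb Q(t)$.

### 3.1 Resolvents in arithmetic progressions

**Lemma 6.** *Let $g$ be good, and let $G\le S_n$ have index $d$. Fix a residue class modulo an integer $q\ge1$. The number of $a_n$ in this class for which $g+a_n\in\mathcal P(T)$ is separable, with Galois group conjugate to a subgroup of $G$, is*
$$\ll T^\varepsilon(1+T^n/q)^{1/d}.$$

*Proof.* Let $\alpha_1,\dots,\alpha_n$ be the roots of $g+t$ over $\mathbb Q(t)$. For a coset $\sigma G$, put
$$\theta_\sigma=\prod_{\tau\in G}\Big(c_0+\sum_{i=1}^nc_i\alpha_{\sigma\tau(i)}\Big).$$
By unique factorisation, different cosets give different polynomials in $c_0,\dots,c_n$. Their degrees are bounded, so we can choose integers $c_i\ll1$ for which the $d$ values $\theta_\sigma$ are distinct.

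The resolvent $\Phi(t,y)=\prod_{\sigma G}(y-\theta_\sigma)$ is symmetric in the $\alpha_i$. It therefore lies in $\mathbb Z[t,y]$ and has bounded degree. It is irreducible over $\mathbb Q$, because it is monic in $y$ and the Galois group $S_n$ permutes its distinct roots transitively.

Suppose $a_n$ is counted. Label the roots of $g+a_n$ so that its Galois group lies in $G$. The corresponding value of $\theta_{\mathrm{id}}$ is a rational integer $y\ll T^{n!}$ with $\Phi(a_n,y)=0$.

Write $a_n=r+qs$ with $0\le r<q$. Apply (A) to the irreducible polynomial $\Phi(r+qs,y)$, with $B_1\asymp1+T^n/q$ and $B_2\asymp T^{n!}$. The monomial $y^d$ occurs, so $B_2^d\le B\le T^{O(1)}$. The number of zeros is thus $O(T^\varepsilon B_1^{1/d})$. ∎

### 3.2 Degenerate families

Let $\xi_1,\dots,\xi_{n-1}$ be the roots of $g'$, with multiplicity. Let $\delta(g)\in\mathbb Z[a_2,\dots,a_{n-1}]$ be
$$\prod_{i<j}\big(g(\xi_i)-g(\xi_j)\big)^2,$$
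multiplied by a fixed power of $n$ to clear denominators. Up to normalisation, this is Bhargava's double discriminant.

**Lemma 7.** *(a) Only $O(T^{m-n})$ of our polynomials $g$ have $\delta(g)=0$.*

*(b) Only $O(T^{m-2})$ exceptional $f\in\mathcal P(T)$ have $g$ not good.*

*Proof.* (a) Give $a_i$ weight $i$. Then $\delta$ is homogeneous of weight $n(n-1)(n-2)$. The critical values of $x^n+x$ are the distinct numbers $(1-1/n)\xi_i$. So the coefficient of $a_{n-1}^{n(n-2)}$ in $\delta$ is a nonzero constant. Each of the $O(T^{m-n})$ choices of $a_2,\dots,a_{n-2}$ therefore leaves $O(1)$ values of $a_{n-1}$.

(b) For $n=3$ every $g$ is good, since $g+t$ is irreducible and its discriminant $-4a_2^3-27t^2$ is not a square in $\mathbb Q(t)$. Let $n\ge4$.

*Suppose $g$ has at least $n-2$ distinct critical values.* The Galois group of $g+t$ over $\mathbb C(t)$ is the monodromy group of $g:\mathbb C\to\mathbb C$. It is transitive, and it has one generator for each critical value. The indices of these generators ($n$ minus the number of cycles) are positive and sum to $n-1$. So all of them are transpositions, except possibly one, which is a 3-cycle or a double transposition.

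If the group is primitive, then (C) shows that $g$ is good. Otherwise, take a nontrivial system of blocks. The transpositions fix every block, so the remaining generator permutes the blocks transitively and has no fixed point. This forces $n=4$ and a double transposition. Then $g$ is a constant plus the square of a monic quadratic. Since $a_1=0$, the polynomial $g$ is even, so $f$ is symmetric and not exceptional.

*Now let $Z\subset\mathbb C^{n-2}$ be the variety of those $g$ with at most $n-3$ distinct critical values.* Consider the Lyashko–Looijenga map $\mathbb C^{n-1}\to\mathbb C^{n-1}$, which sends $(a_2,\dots,a_n)$ to the non-leading coefficients of $\prod_i(t-f(\xi_i))$. It is weighted homogeneous. If all $f(\xi_i)$ vanish, then $f'\mid f$, so $f=x^n$. The fibre over $0$ is thus $\{0\}$, and hence the map is finite.

Monic polynomials of degree $n-1$ with at most $n-3$ distinct roots form a variety of dimension $n-3$. Its preimage is $Z\times\mathbb C$, so $\dim Z\le n-4$. Therefore, for $g\in Z$, the point $(a_2,\dots,a_{n-2})$ lies on a fixed hypersurface in $\mathbb C^{n-3}$.

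Every side of our box has length $\gg T^2$, so there are $O(T^{m-n-2})$ such points. Each leaves $O(1)$ values of $a_{n-1}$, since $\delta(g)=0$, and $O(T^n)$ values of $a_n$. ∎

### 3.3 Imprimitive groups

Suppose the Galois group of an exceptional $f\in\mathcal P(T)$ preserves a partition into $k\ge2$ blocks of size $l\ge2$. The stabiliser of such a partition has index
$$d=\prod_{j=1}^k\binom{jl-1}{l-1}.$$
If $k\ge3$, the factors $j=2$ and $j=k$ give $d\ge3(n-1)$. If $k=2$ and $l\ge4$, then $d\ge\binom{n-1}2\ge3(n-1)$. In both cases $d\ge2n$. Lemma 7(b) and Lemma 6 with $q=1$ bound the number of such $f$ by
$$O(T^{m-2}+T^{m-1+n/d+\varepsilon})=O(T^{m-1/2+\varepsilon}).$$

There remain the cases $k=2$, $n\in\{4,6\}$. Here $f=h\bar h$, with $h$ monic of degree $l$ over a quadratic field $\mathbb Q(\sqrt e)$, where $e$ is a squarefree integer. The coefficient of $x^{l-i}$ in $h$ is $(r_i+s_i\sqrt e)/2$, where
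$$r_i,s_i\in\mathbb Z,\qquad r_i\ll T^i,\qquad s_i\sqrt{|e|}\ll T^i,\qquad r_1=0 .$$

- If $n=4$, then $s_1\ne0$, since $f$ is not symmetric. So $|e|\ll T^2$, and the count is $\ll T^2\sum_e T^3/|e|\ll T^5\log T$.
- If $n=6$, then some $s_i\ne0$, so $|e|\ll T^6$. There are $O(T^8)$ choices of $r_2,r_3,s_1,s_2$, and the count is $\ll T^8\sum_eT^3/\sqrt{|e|}\ll T^{14}$.

As $m=6$ and $m=15$ respectively, both bounds are acceptable in (1).

### 3.4 Primitive groups

Call a number field $K$ of degree $n$ *admissible* if its Galois group, acting on the $n$ embeddings, is primitive and is not $S_n$. Let $D_K$ be its absolute discriminant. The next two facts are taken from Bhargava's argument [Bh].

**Lemma 8.** *Let $p>n$ be prime and $1\le j\le n-1$. Suppose $f\in\mathcal P(T)$ has at most $n-j$ distinct roots in $\overline{\mathbb F}_p$.*

*(a) Given $a_1,\dots,a_{n-j}$, there are $O(1)$ possibilities for $f$ modulo $p$.*

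*(b) If $j\ge2$, then $p\mid\delta(g)$.*

*Proof.* (a) Put $r=n-j$. Write $f\equiv\prod_{i=1}^r(x-z_i)^{n_i}$ with all $n_i\ge1$, where the $z_i$ need not be distinct. Fix the $n_i$. By Newton's identities, the sums $\sum_in_iz_i^k$ are known for $1\le k\le r$.

These $r$ forms have no common zero other than $0$. Indeed, after grouping equal nonzero $z_i$, this follows from the Vandermonde determinant, as no nonempty subsum of the $n_i$ vanishes modulo $p$. Bézout's theorem now gives at most $r!$ solutions.

(b) Modulo $p$, the polynomial $\gcd(f,f')$ has degree at least $2$. So two roots of $g'$, counted with multiplicity, share the critical value $-a_n$. ∎

The following is the central estimate.

**Proposition 9.** *Fix $\eta>0$ and let $V\ge2$. There are $O_\eta(V^{m-1/2+\varepsilon})$ irreducible $f\in\mathcal P(V)$ for which $K=\mathbb Q[x]/(f)$ is admissible and $D_K\ge\eta V^{2n-2}$.*

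*Proof.* Such $f$ are exceptional. By Lemma 7(b), we may assume that $g$ is good.

Let $p>n$ and put $k_p=v_p(D_K)$. Ramification at $p$ is tame, so $k_p$ is the index of a generator of inertia. Hence $k_p\le n-1$, and $k_p\ne1$ by (C). Also, $n-k_p$ is the sum of the residue degrees of the primes of $K$ above $p$. Since $f$ modulo $p$ is the characteristic polynomial of an element acting on $\mathcal O_K/p\mathcal O_K$, it has at most $n-k_p$ distinct roots.

For $1\le j\le n-1$, let $Q_j$ be the product of the primes $p>n$ with $k_p\ge j$. Then $Q_{j+1}\mid Q_j$ and $Q_1=Q_2=:q$. The primes $p\le n$ contribute a bounded factor to $D_K$, so
$$q^2Q_3\cdots Q_{n-1}\gg V^{2n-2}.\tag{2}$$
Moreover $q\le|\operatorname{disc}f|\le V^{O(1)}$. By Lemma 8(a) and the divisor bound, we obtain:

$(*)$ Given $Q_j$ and $a_1,\dots,a_{n-j}$, the coefficient $a_{n-j+1}$ lies in one of $O(V^\varepsilon)$ classes modulo $Q_j$.

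Combine the case $j=1$ with Lemma 6, applied to each proper subgroup of $S_n$. Given $g$ and $q$, the number of possible $a_n$ is then
$$\ll V^\varepsilon(1+V^n/q)^{1/2}.\tag{3}$$

*Case 1: $q>V^{n-1}$.* If $\delta(g)\ne0$, then $q\mid\delta(g)$ by Lemma 8(b), so $g$ leaves $O(V^\varepsilon)$ values of $q$. By (3), these $f$ number $O(V^{m-1}\cdot V^{1/2+\varepsilon})$.

If $\delta(g)=0$, use Lemma 7(a) and Lemma 6 with modulus $1$. These $f$ number $O(V^{m-n}\cdot V^{n/2+\varepsilon})$, which is smaller.

*Case 2: $q\le V^{n-1}$.* Fix $q,Q_3,\dots,Q_{n-1}$. Choose $a_2,\dots,a_{n-1}$ successively using $(*)$, and then choose $a_n$ using (3). The number of choices is
$$\ll V^\varepsilon\Big(\frac{V^n}{q}\Big)^{1/2}\,\frac{V^{n-1}}{q}\prod_{j=3}^{n-1}\Big(1+\frac{V^{n-j+1}}{Q_j}\Big)\ll\frac{V^{m-1+n/2+\varepsilon}}{qE},$$
where
$$E=q^{1/2}\prod_{j=3}^{n-1}\min(Q_j,V^{n-j+1}).$$

We claim that $E\gg V^{(n-1)/2}$. If $Q_j\le V^{n-j+1}$ for all $j\ge3$, then $E\ge(q^2Q_3\cdots Q_{n-1})^{1/4}$, and (2) proves the claim.

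Otherwise $Q_j>V^{n-j+1}$ for some $3\le j\le n-1$. The factors of $E$ with indices $3,\dots,j$ are then all at least $V^{n-j+1}$. Hence
$$E\ge V^{(j-2)(n-j+1)}\ge V^{n-2}\ge V^{(n-1)/2},$$
and the claim holds again.

So each tuple $(q,Q_3,\dots,Q_{n-1})$ contributes $O(V^{m-1/2+\varepsilon}/q)$. Each $q$ has $O(V^\varepsilon)$ tuples of divisors. Summing over $q\le V^{n-1}$ completes the proof. ∎

To remove the condition on $D_K$, we pass to a shortest element of trace zero, as in the Hunter–Schmidt method of counting fields. The *house* of an algebraic integer is the largest modulus of its conjugates. For admissible $K$, let $\lambda(K)\ge1$ be the least house of a nonzero element of the trace-zero lattice $\mathcal O_K^0$.

This lattice has rank $n-1$. Its covolume is $O(D_K^{1/2})$, because the orthogonal sum $\mathbb Z\oplus\mathcal O_K^0$ has index at most $n$ in $\mathcal O_K$. Minkowski's theorem therefore gives
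$$D_K\gg\lambda(K)^{2n-2}.$$
By primitivity, every nonzero element of $\mathcal O_K^0$ generates $K$. Applying Proposition 9 to the minimal polynomial of a shortest one gives
$$\#\{K\text{ admissible}:\ V/2\le\lambda(K)<V\}\ll V^{m-1/2+\varepsilon},\tag{4}$$
where fields are counted up to isomorphism.

A field in (4) can be defined by some $f\in\mathcal P(T)$ only if $V\le2T$. Distinct points of $\mathcal O_K^0$ are at distance $\gg V$, so by packing there are $O((T/V)^{n-1})$ such $f$. Summing over powers of two, the primitive groups contribute
$$\ll\sum_{V\le2T}V^{m-1/2+\varepsilon}(T/V)^{n-1}\ll T^{m-1/2+\varepsilon},$$
since $m-1/2>n-1$. This proves (1), and hence Theorem 3. ∎

## 4. Three further counts

### 4.1 Non-cyclic matrices

**Lemma 10.** *Let $n\ge3$, and suppose $R_{n-1}(T)\ll T^{n^2-3n+3+\varepsilon}$. Then there are $O(T^{2m+\varepsilon})$ non-cyclic $n\times n$ integer matrices with $\|A\|\le T$.*

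*Proof.* Such a matrix has an eigenvalue $\alpha$ with $\operatorname{rank}(A-\alpha I)\le n-2$. As $\alpha$ is a multiple root of $\chi_A$, its degree is at most $n/2<n-1$. After conjugating by a permutation matrix, we may assume that the last row of $A-\alpha I$ is a complex linear combination of the other rows.

The upper left $(n-1)\times(n-1)$ block $B$ of $A$ also has the eigenvalue $\alpha$. Hence $\chi_B$ is reducible, and there are $O(T^{n^2-3n+3+\varepsilon})$ choices of $(B,\alpha)$. There are $O(T^{n-1})$ choices for the remaining entries of the first $n-1$ rows.

The last row then lies in a known complex affine space of dimension at most $n-2$, which leaves $O(T^{n-2})$ choices. The exponents add up to $n^2-n+\varepsilon$. ∎

### 4.2 Symmetric quartics

**Lemma 11.** *For $n=4$, there are $O(T^{13})$ integer matrices with $\|A\|\le T$ for which $\chi_A$ is symmetric.*

*Proof.* The matrix $A_0=4A-(\operatorname{tr}A)I$ satisfies $\operatorname{tr}A_0=\operatorname{tr}A_0^3=0$. It suffices to show that there are $O(T^{12})$ possible $A_0$. Write
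$$A_0=\begin{pmatrix}a&u\\ v&B\end{pmatrix},\qquad M=B+aI,$$
with $B$ of size $3\times3$. Since $\operatorname{tr}M=2a$, the matrix $M$ determines $a$ and $B$. The cubic condition reads
$$3uMv=-a^3-\operatorname{tr}B^3 .$$
For fixed $M$ and $v$, take differences of solutions $u$. This shows that it is enough to count the solutions of $uMv=0$ with all entries $O(T)$.

Those with $u=0$ or $v=0$ number $O(T^{12})$. Otherwise, let $u_0,v_0$ be primitive vectors parallel to $u,v$. The lattice $\{M:u_0Mv_0=0\}$ has rank $8$ and covolume $|u_0||v_0|$.

This lattice contains eight independent vectors of length $O(T)$. They can be chosen among the matrices with a single nonzero column annihilated by $u_0$, or a single nonzero row annihilating $v_0$. By (D), there are $O(T^8/(|u_0||v_0|))$ choices of $M$. Finally,
$$\sum_{0<|u|\ll T}\frac1{|u_0|}\ll\sum_{0<|u_0|\ll T}\frac{T}{|u_0|^2}\ll T^2,$$
and likewise for $v$. The total is $O(T^{12})$. ∎

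### 4.3 Integer eigenvalues

Let $S(T)$ count the pairs $(A,\ell)$, where $A$ is an integer matrix with distinct eigenvalues and $\|A\|\le T$, and $\ell\subset\mathbb Q^n$ is an eigenline of $A$.

**Proposition 12.** *For $n\ge3$, we have $S(T)=c\,T^{2m+1}\log T+O(T^{2m+1})$.*

*Proof.* Below, $v$ runs over primitive vectors of $\mathbb Z^n$. The lattice $L_v=\mathbb Z^n\cap v^\perp$ has covolume $|v|$. Let $\mu(v)\ge1$ be its largest successive minimum, so that $|v|\le\mu(v)^{n-1}$.

The integer matrices with eigenvector $v$ form the lattice
$$\Lambda_v=\mathbb ZI\oplus\{B:\text{ every row of }B\text{ lies in }L_v\}.$$
It has rank $2m+1$ and largest successive minimum $O(\mu(v))$. The component of $I$ orthogonal to the second summand is $vv^{\mathsf T}/|v|^2$, which has length $1$. So $\Lambda_v$ has covolume $|v|^n$.

If $A$ has distinct eigenvalues and $Av=\alpha v$, then the rows of $A-\alpha I$ span $v^\perp$. Hence only vectors with $\mu(v)\le Y$ contribute to $S(T)$, where $Y$ is a sufficiently large constant multiple of $T$. The discriminant of $\chi_A$ does not vanish identically on $\Lambda_v\otimes\mathbb R$. So (D) gives
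$$S(T)=\frac{T^{2m+1}}2\sum_{\mu(v)\le Y}\frac{W(v/|v|)+O(\mu(v)/T)}{|v|^n}.\tag{5}$$

We claim that, for $R,Z\ge1$,
$$\#\{v:\ |v|\le R,\ \mu(v)>Z\}\ll R^{n+1}Z^{1-n}.\tag{6}$$
For such a $v$, take independent vectors attaining the first $n-2$ minima of $L_v$. By Minkowski's second theorem, the product of their lengths is $O(R/Z)$. The integer vectors orthogonal to them form a primitive rank two lattice $\Pi$, which contains $v$ and has covolume $\Delta\ll R/Z$.

The lattice $\Pi$ contains $O(1+R^2/\Delta)=O(R^2/\Delta)$ primitive vectors of length at most $R$. Indeed, either these are all collinear, or (D) applies. Summing over $\Pi$ by (B) gives $O(R^2(R/Z)^{n-1})$, which is (6).

Split the range $|v|\le Y^{n-1}$ dyadically. Taking $Z=Y$ in (6) gives
$$\sum_{|v|\le Y^{n-1},\ \mu(v)>Y}|v|^{-n}\ll1 .$$
Next, integrate (6) over $Z\ge R^{1/(n-1)}$. Since $n\ge3$, this gives $\sum_{|v|\le R}\mu(v)\ll R^{n+1/(n-1)}$. Consequently
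$$\sum_{|v|\le Y^{n-1}}\mu(v)|v|^{-n}\ll Y .$$
Thus the sum in (5) equals $\sum_{|v|\le Y^{n-1}}W(v/|v|)|v|^{-n}+O(1)$.

The function $W$ is Lipschitz. Indeed, unit vectors at distance $\eta$ are related by a rotation $I+O(\eta)$. Conjugation by this rotation preserves Euclidean volumes and changes $\|\cdot\|$ by a factor $1+O(\eta)$.

Comparison with an integral, followed by Möbius inversion, now gives
$$\sum_{|v|\le R}\frac{W(v/|v|)}{|v|^n}=\frac{\log R}{\zeta(n)}\int_{S^{n-1}}W(\omega)\,d\omega+O(1).$$
Taking $R=Y^{n-1}$ completes the proof. ∎

## 5. Proof of Theorem 1

The eigenvalues of a matrix with $\|A\|\le T$ are $O(T)$. For $n=2$, there are therefore $O(T^2)$ reducible characteristic polynomials, and the non-cyclic matrices are scalar. Theorem 2 gives $R_2(T)\ll T^{3+\varepsilon}$. This is the hypothesis of Lemma 10 for $n=3$. For larger $n$, that hypothesis is supplied by Theorem 1 for $n-1$, so we may argue by induction.

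Divide the matrices counted by $M_n(T)$ into five classes.

1. *Non-cyclic matrices.* By Lemma 10, there are $O(T^{2m+\varepsilon})$.

2. *Matrices with $\chi_A$ exceptional.* These are cyclic. By Theorems 2 and 3, there are $O(T^{2m+1/2+\varepsilon})$.

3. *Matrices with $\chi_A$ irreducible and symmetric.* These occur only for $n=4$. By Lemma 11, there are $O(T^{2m+1})$.

4. *Cyclic matrices with $\chi_A$ reducible, but with no irreducible factor of degree $n-1$.* For $n=3$, the polynomial $\chi_A$ has three integer roots, so it has $O(T^3)=O(T^m)$ possible values. For $n\ge4$, it is a product of two monic factors of degrees $k,n-k\ge2$. The number of such products is
$$\ll T^{k(k+1)/2+(n-k)(n-k+1)/2}=T^{m+n-k(n-k)}\le T^m .$$
By Theorem 2, this class has $O(T^{2m+\varepsilon})$ members.

5. *Matrices with $\chi_A$ the product of a linear factor and an irreducible factor of degree $n-1$.* Each is counted exactly once by $S(T)$. Every other matrix counted by $S(T)$ lies in class 4 and is counted at most $n$ times. By Proposition 12, this class has $c\,T^{2m+1}\log T+O(T^{2m+1})$ members.

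Since $2m+1=n^2-n+1$, adding the five classes gives the formula for $M_n(T)$. Classes 1, 4 and 5 give the formula for $R_n(T)$. For $n\ne4$, the matrices without an integer eigenvalue lie in classes 1, 2 and 4, which proves the last assertion. ∎
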